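\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,amscd,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\calG}{{\mathcal G}}
\newcommand{\calN}{{\mathcal N}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calP}{{\mathcal P}}
\newcommand{\sfp}{{\mathsf p}}
\newcommand{\hE}{\widehat{E}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\hofib}{\operatorname{hofib}}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\cov}[1]{\langle #1\rangle}

\numberwithin{equation}{section}

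\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Optimal delooping of diffeomorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For a closed oriented manifold $V$, the group of diffeomorphisms of $V\times D^k$ relative to the boundary is a $(k+1)$-fold loop space. We prove that it does not have the homotopy type of a $(k+2)$-fold loop space, under a restriction on the dimensions which always holds if $\dim V+k\geq 10$. In particular Morlet's delooping is the best possible. We also prove that $\Top(d)/\OO(d)$ is not an $H$-space for any $d\geq 6$.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Let $M$ be a compact smooth manifold of dimension $d$, and let $\Diff_\partial(M)$ be the group of its diffeomorphisms equal to the identity near the boundary. When $M=V\times D^k$ with $V$ closed, diffeomorphisms can be placed side by side in $k$ directions as well as composed, which makes this group a $(k+1)$-fold loop space~\cite{Budney}. For a disc the delooping is given by Morlet's theorem~\cite{BL,KS}:
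\begin{equation}\label{eq:morlet}
B\Diff_\partial(D^d)\simeq\Omega^d_0\bigl(\Top(d)/\OO(d)\bigr),\qquad d\neq 4.
\end{equation}
(Here $\Top(d)$ is the group of homeomorphisms of $\R^d$, and the subscript $0$ denotes the base component. The two loop structures are compared in~\cite{ST}.) These results bound the number of deloopings from below and leave open what this number is. In this paper we prove the matching upper bound. Put $n=\lfloor d/2\rfloor$. Our main result, Theorem~\ref{t:diff}, says that {\it if $M$ is oriented, $d\geq 6$, and
\begin{equation}\label{eq:hyp}
H^k(M,\partial M;\Q)\neq 0,\qquad k\leq 4n-8,
\end{equation}
then $\Diff_\partial(M)$ is not a homotopy retract of any $(k+2)$-fold loop space.} The loop structure that we exclude is not assumed to be related to the composition of diffeomorphisms. The inequality in~\eqref{eq:hyp} is automatic for $d=8$ and for $d\geq 10$.

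Thus $\Diff_\partial(V\times D^k)$ deloops exactly $k+1$ times in this range, and the diffeomorphism group of a closed oriented manifold of dimension $\geq 6$ is never a double loop space. We also show that $B\Diff_\partial(D^d)$ is not a $(d+1)$-fold loop space for any $d\geq 8$, and that no connected cover of $\Top(d)/\OO(d)$ is an $H$-space for $d\geq 6$, see Theorem~\ref{t:discs}. We have no result in dimensions $4$ and $5$, and in dimensions $6$, $7$, $9$ the largest values of $k$ remain open, see Remark~\ref{r:range}.

For some manifolds, such as spheres, an upper bound comes from a Lie group which is a retract of the diffeomorphism group. A disc with fixed boundary has no such symmetry, and to our knowledge even an infinite loop structure on $\Diff_\partial(D^d)$ had not been excluded. The usual approximations do not help: the identity component of this group is rationally an infinite loop space, and $\Top(d)/\OO(d)$ agrees in a range with the infinite loop space $\Top/\OO$. The closest result that we know concerns framed long knots, where Sakai~\cite{Sakai} found a non-zero Browder bracket. Such a bracket prevents one given little cubes action from extending, but it does not exclude other actions. Our invariant comes from the derivative of a diffeomorphism. For discs the derivative map was first shown to be non-zero on a homotopy group by Crowley, Schick, and Steimle~\cite{CSS}, in dimension $11$ and at the prime $2$. We work at a large prime and use a different method.

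The proof has three steps. Let $\calG_H$ be the gauge group of the tangent bundle of $M$ with its structure group extended to $H$. Set $N=4n-5$, and let $S$ be the completion of the sphere $S^N$ at a large prime $p$. First, smoothing theory and the Pontryagin class $\sfp_{n-1}$ give maps
\begin{equation}\label{eq:step1}
X\cov2\longrightarrow\Diff_\partial(M)_0\stackrel{\delta}{\longrightarrow}\Omega^kS,\qquad
X=\hofib\bigl(\calG_{\SO(d)}\to\calG_{\Top(d)}\bigr),
\end{equation}
where $\cov2$ denotes the $2$-connected cover. Second, we replace $\Top(d)$ by the automorphism group of the $p$-completed little discs operad $\hE_d$, and obtain a space $X'$ together with an equivalence
\begin{equation}\label{eq:step2}
\Map(X'\cov2,S)\stackrel{\simeq}{\longrightarrow}\Map(X\cov2,S),
\end{equation}
see Section~\ref{s:gauge}. This combines two known theorems. By Krannich and Kupers~\cite{KK}, an iterated loop space of $\Aut(E_d)/\Top(d)$ is an infinite loop space. By McGibbon's extension~\cite{McG} of Miller's theorem~\cite{Miller}, simply connected infinite loop spaces have no essential maps to $S$. Third, we find a sphere in $X'$ for which the composition
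\begin{equation}\label{eq:step3}
S^{N-k}\longrightarrow X'\stackrel{\delta}{\longrightarrow}\Omega^kS
\end{equation}
has degree prime to $p$.

The role of this sphere is easy to explain. A map from $S^{N-k}$ to a $(k+2)$-fold loop space extends over $\Omega^{k+2}S^{N+2}$. The latter space has one more Dyer--Lashof operation on its bottom class than $\Omega^kS^N$, and for this reason it admits no map to $\Omega^kS$ of degree prime to $p$. The group $\Diff_\partial(M)$ itself need not contain a sphere as in~\eqref{eq:step3}, but by~\eqref{eq:step2} it behaves with respect to maps to $\Omega^kS$ as if it did. The homotopy theory needed here is collected in Section~\ref{s:sphere}, and the argument is carried out in Part~\ref{part2}.

The sphere exists because in degrees up to about $2p$ the action of $\SO(d)$ on $\hE_d$ depends on only one characteristic class, which is not $\sfp_{n-1}$. This is proved in Part~\ref{part1}. Over the reals the corresponding statement is due to Khoroshkin and Willwacher~\cite{KW}. We cannot use it, since we need one prime that works in all arities at once. We use instead the Grothendieck--Teichm\"uller symmetries of $\hE_d$ found by Boavida de Brito and Horel~\cite{BH}, in the way Sullivan used Galois symmetries for the Adams conjecture~\cite{Sullivan}.

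\section{Maps to a completed sphere}\label{s:sphere}

\subsection{Conventions}\label{ss:conv}
We work in the $\infty$-category of spaces, so that limits, colimits, fibers, and retracts are understood in the homotopy sense. We write $\tau_tY$ for the $t$-th Postnikov section of $Y$, and call $Y$ {\it truncated} if $Y\simeq\tau_tY$ for some $t$. For a pointed space, $Y\cov t$ is the $t$-connected cover of the base component.

The letter $p$ denotes an odd prime. A space is {\it $p$-complete} if it is local with respect to mod $p$ homology equivalences. This property passes to limits and to components. A nilpotent space is $p$-complete if and only if its homotopy groups are Ext-$p$-complete~\cite{Bousfield,BK}. The $p$-completion of a nilpotent space $Y$ is denoted by $\widehat Y$.

\subsection{$S$-equivalences}\label{ss:S_equiv}
Fix an odd integer $N\geq 3$ and let $S=\widehat{S^N}$.

\begin{definition}\label{d:S_equiv}
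A map $f$ is an {\it $S$-equivalence} if $\Map(f,S)$ is an equivalence. A space $Y$ is {\it $S$-acyclic} if $Y\to *$ is an $S$-equivalence. A pointed space $Y$ is {\it negligible} if $Y\cov2$ is $S$-acyclic.
\end{definition}

If $f$ is an $S$-equivalence, then $\Map(f,\Omega^mS)=\Omega^m\Map(f,S)$ is an equivalence for every $m\geq 0$.

\begin{lemma}\label{l:S_equiv}
\textup{(i)} The class of $S$-equivalences contains the mod $p$ homology equivalences, and is closed under colimits and finite products.

\textup{(ii)} A map whose fibers are all $S$-acyclic is an $S$-equivalence.

\textup{(iii)} The functor $\Omega^m\Sigma^m$ preserves $S$-equivalences of connected pointed spaces.

\textup{(iv)} Every simply connected infinite loop space is $S$-acyclic.
\end{lemma}

\begin{proof}
(i) holds because $S$ is $p$-complete, $\Map(-,S)$ takes colimits to limits, and $\Map(Y\times Y',S)=\Map(Y',\Map(Y,S))$.

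(ii) is Zabrodsky's lemma: a map $E\to B$ is the colimit over $b\in B$ of the maps $E_b\to *$.

(iii). By May's approximation theorem~\cite{May}, $\Omega^m\Sigma^mY$ is obtained by successive pushouts along the maps $E_m(i)\times_{\Sigma_i}W_i\to E_m(i)\times_{\Sigma_i}Y^i$, where $E_m$ is the little discs operad and $W_i\subset Y^i$ is the fat wedge. Since $W_i$ is a colimit of powers of $Y$, the claim follows from (i).

(iv). McGibbon~\cite{McG} deduces from~\cite{Miller} that the space of based maps from a connected infinite loop space with torsion fundamental group to the profinite completion of a finite nilpotent complex is contractible. The space $S$ is a factor of the profinite completion of $S^N$.
\end{proof}

The first part of the next lemma is the principle behind Neisendorfer's theorem on connected covers~\cite{Neis}.

\begin{lemma}\label{l:covers}
\textup{(i)} For $t\geq 2$ the map $Y\cov t\to Y\cov2$ is an $S$-equivalence.

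\textup{(ii)} Let $F\to E\to B$ be a fiber sequence of pointed spaces with $F$ negligible. Then $E\cov2\to B\cov2$ is an $S$-equivalence. In particular $E$ is negligible if and only if $B$ is.

\textup{(iii)} If $\Omega B$ is negligible, then so is $B$.
\end{lemma}

\begin{proof}
For $i\geq 3$ the fiber $K(\pi_iY,i-1)$ of $Y\cov i\to Y\cov{i-1}$ is a simply connected infinite loop space. So (i) follows from Lemma~\ref{l:S_equiv}~(ii) and~(iv). For (ii), let $F'$ be the fiber of $E\cov3\to B\cov3$. It is $2$-connected and $F'\cov3\simeq F\cov3$, so by (i) it is $S$-acyclic. Hence $E\cov3\to B\cov3$ is an $S$-equivalence, and we apply (i) again. Statement (iii) is the case $E=*$.
\end{proof}

\subsection{The obstruction}\label{ss:obstruction}
The following is an application of the classical method of Dyer--Lashof operations and Nishida relations.

\begin{lemma}\label{l:obstruction}
Let $p>N$ and $0\leq k\leq N-2$. There is no map $g\colon\Omega^{k+2}S^{N+2}\to\Omega^kS$ whose restriction to the bottom sphere is a unit of $\pi_{N-k}\Omega^kS=\Z_p$.
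\end{lemma}

\begin{proof}
We recall the facts that we need from~\cite{DL} and~\cite[Parts~I and~III]{CLM}. Let $u\in H_2(\Omega^\infty\Sigma^\infty S^2;\F_p)$ be the fundamental class. For $m\geq 1$ the Hopf algebra $H_*(\Omega^{2m-1}S^{2m+1};\F_p)$ embeds in $H_*(\Omega^\infty\Sigma^\infty S^2;\F_p)$. In degrees $<2p^2$ it is the free graded commutative algebra on the primitive classes
\[
u,\qquad Q^su,\quad\beta Q^su\quad(2\leq s\leq m),
\]
where $\deg Q^su=2+2s(p-1)$. Moreover $Q^1u=u^p$, and the Nishida relation for the dual of the first Steenrod power reads
\begin{equation}\label{eq:nishida}
\mathrm P^1_*Q^su=(s-1)\,Q^{s-1}u.
\end{equation}

Suppose that $g$ exists. Looping it, we can assume $k=N-2$. Write $N=2l+1$. The source of $g$ is $\Omega^{2l+1}S^{2l+3}$, and its target $B$ is the completion of $\Omega^{2l-1}S^{2l+1}$.

We first check that $g_*(u^p)\neq 0$ in mod $p$ homology. The generator $v\in H^2(B;\Z_p)$ is the iterated cohomology suspension of a class of $S$, so modulo $p$ one has $v^p=\mathrm P^1v=0$. Write $v^p=pw$ with $w\in H^{2p}(B;\Z_p)$. The integral class $u^p$ is the image of the fundamental class of $(S^2)^p$, whence $\langle g^*v^p,u^p\rangle=p!\,\langle g^*v,u\rangle^p$. By assumption $\langle g^*v,u\rangle$ is a unit. Therefore $\langle g^*w,u^p\rangle$ is a unit, as required.

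By~\eqref{eq:nishida} the primitive class $z=g_*(Q^{l+1}u)$ satisfies
\[
(\mathrm P^1_*)^lz=l!\,g_*(u^p)\neq 0.
\]
Its degree $2+2(l+1)(p-1)$ is less than $2p^2$. But in degrees $<2p^2$ the primitives of $H_*(B;\F_p)$ are spanned by $u$, $u^p$, and the classes $Q^su$, $\beta Q^su$ with $2\leq s\leq l$. All these have degree $\leq 2+2l(p-1)$, which is a contradiction.
\end{proof}

\part{Rotations of the completed little discs operad}\label{part1}

\section{Completed operads}\label{s:operads}

\subsection{The operad $\hE_d$}\label{ss:Ehat}
By an operad we mean an $\infty$-operad~\cite{HA}, and $\Op(\calO,\calP)$ is the space of morphisms. Each tree $T$ generates a colored operad, and the formula $\calP(T)=\Op(T,\calP)$ embeds operads fully faithfully in presheaves of spaces on the category of trees~\cite{CM,HM}. In particular
\begin{equation}\label{eq:limit}
\Op(\calO,\calP)\simeq\lim_{T\to\calO}\calP(T).
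\end{equation}
An operad is {\it reduced} if it has one color and contractible spaces of operations in arities $0$ and $1$. In this case $\calP(T)$ is the product of the spaces of operations at the vertices of $T$. A functor that preserves finite products can therefore be applied objectwise to a reduced operad, and it produces a reduced operad.

Let $\calC$ be the $\infty$-category of reduced operads whose spaces of operations are simply connected and $p$-complete. The functors $\tau_t$ preserve $\calC$. From now on $d\geq 4$. The objectwise completion $\hE_d$ of the little discs operad lies in $\calC$, and
\begin{equation}\label{eq:corep}
\Op(\hE_d,\calP)\simeq\Op(E_d,\calP),\qquad\calP\in\calC.
\end{equation}
We denote by $Z_d$ the universal cover of $B\Aut(\hE_d)$.

\begin{lemma}\label{l:aut}
\textup{(i)} The space $Z_d$ is $p$-complete.

\textup{(ii)} For $i\geq 2$ the $i$-th homotopy group of the fiber of $\Aut(E_d)\to\Aut(\hE_d)$ is uniquely $p$-divisible.

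\textup{(iii)} For any operad $\calO$ and any $\calP\in\calC$, the space $\Op(\calO,\tau_t\calP)$ is truncated and $p$-complete, and its components are nilpotent.
\end{lemma}

\begin{proof}
(i). By~\eqref{eq:limit} the identity component of $\Aut(\hE_d)$ is $p$-complete. It is nilpotent, being an $H$-space, so its homotopy groups are Ext-$p$-complete. Up to a shift these are the homotopy groups of $Z_d$.

(ii). By~\eqref{eq:limit} and~\eqref{eq:corep} the base component of the fiber is that of the limit, over $T\to E_d$, of the pointed spaces $\hofib(E_d(T)\to\hE_d(T))$. Each of these spaces has the stated property. The property says that the degree $p$ map of $S^2$ induces a self-equivalence of the double loop space, so it passes to limits.

(iii). The first two properties follow from~\eqref{eq:limit}. A diagram of simply connected spaces has natural untwisted Postnikov invariants. Taking limits, we see that $\Op(\calO,\tau_s\calP)$ is the fiber of a map
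\[
\Op(\calO,\tau_{s-1}\calP)\longrightarrow\lim_{T\to\calO}K(\pi_s\calP(T),s+1).
\]
If the source of a map has nilpotent components, then so does its fiber~\cite[Ch.~II, \S2]{HMR}. We conclude by induction on $s$.
\end{proof}

\subsection{Tower associated to $E_2$}\label{ss:tower}
The spaces $E_2(T)$ are classifying spaces of finite products of pure braid groups. They are not nilpotent, and we replace their completions by towers. Let $\gamma_rG$ be the lower central series of a finitely generated group $G$. For $r\geq 2$ define $\Lambda_r(BG)$ as the $p$-completion of $B(G/\gamma_rG)$, which is the classifying space of the pro-$p$ completion of $G/\gamma_rG$. This is a functor of the groupoid $BG$, and it preserves finite products. We obtain a tower of reduced operads $\Lambda E_2=\{\Lambda_rE_2\}_{r\geq 2}$ with an action of $\SO(2)$, and an equivariant map $E_2\to\Lambda E_2$.

\begin{lemma}\label{l:braids}
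Let $G$ be a finite product of pure braid groups, and let $Y$ be a truncated $p$-complete space with nilpotent components. Then
\[
\colim_r\Map(\Lambda_r(BG),Y)\longrightarrow\Map(BG,Y)
\]
is an equivalence.
\end{lemma}

\begin{proof}
Since $Y$ is $p$-complete, we can replace $\Lambda_r(BG)$ by $B(G/\gamma_rG)$. Each component of $Y$ is a finite tower of principal fibrations with Eilenberg--MacLane fibers, and filtered colimits commute with finite limits. So it suffices to show that
\begin{equation}\label{eq:good}
\colim_rH^*(G/\gamma_rG;A)\cong H^*(G;A)
\end{equation}
for every abelian group $A$ with trivial action.

If $G$ is non-trivial, forgetting a strand gives $G=F\rtimes G'$, where $F$ is finitely generated free and $G'$ is a product of pure braid groups with fewer strands, acting trivially on $H_1(F)$. By Falk and Randell~\cite{FR}, this implies $G/\gamma_rG=F/\gamma_rF\rtimes G'/\gamma_rG'$. Consider the spectral sequences of these extensions, with second terms
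\[
H^a\bigl(G'/\gamma_rG';H^b(F/\gamma_rF;A)\bigr).
\]
For a free group and $b\geq 2$ the tower $\{H_b(F/\gamma_rF;\Z)\}_r$ is pro-trivial~\cite[Ch.~IV, \S4]{BK}. Thus for $b\geq 2$ and any $r$ the map $H^b(F/\gamma_rF;A)\to H^b(F/\gamma_{r'}F;A)$ is zero for large $r'$, and the rows $b\geq 2$ vanish in the colimit. In the rows $b=0,1$ the coefficients are $H^b(F;A)$ with trivial action. By induction~\eqref{eq:good} holds for $G'$, so the colimit is the spectral sequence of $F\rtimes G'$.
\end{proof}

We need one fact about the Grothendieck--Teichm\"uller group. The operad of fundamental groupoids of $E_2$ is equivalent to the operad of parenthesized braids. The pro-$p$ Grothendieck--Teichm\"uller group acts on the pro-$p$ completion of the latter. In arity two it acts on the fundamental group $\Z_p$ by the cyclotomic character, which is onto $\Z_p^\times$; see~\cite[\S4]{Drinfeld} and~\cite{BH}. Passing to the lower central series quotients, we get for each $u\in\Z_p^\times$ an automorphism of the tower $\Lambda E_2$ which is multiplication by $u$ on $\pi_1\Lambda_rE_2(2)=\Z_p$.

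\begin{lemma}\label{l:cover}
The universal cover of $B\Aut(\Lambda E_2)$ is $K(\Z_p,2)$, and the action of $\SO(2)$ lifts to the completion map $B\SO(2)\to K(\Z_p,2)$. Multiplication by any $u\in\Z_p^\times$ is realized by a deck transformation.
\end{lemma}

\begin{proof}
All the spaces $\Lambda_rE_2(T)$ are connected and $1$-truncated. Thus $\Aut(\Lambda E_2)$ is $1$-truncated, and its fundamental group consists of the families of central elements $z_{r,T}\in\pi_1\Lambda_rE_2(T)$ compatible with all the structure maps. Evaluation at the binary corolla is a homomorphism from this group to $\Z_p$.

It is injective. Indeed, a family which is trivial at the binary corolla is trivial at every binary tree. By compatibility with the composition it is then trivial at every corolla, and hence at every tree. The full rotation is sent to a generator of $\Z\subset\Z_p$. Since the $z_{r,T}$ lie in pro-$p$ groups and the structure maps are continuous, one can take $p$-adic powers of a family, so the homomorphism is also surjective. Finally, conjugation by the automorphism described before the lemma corresponds to multiplication by $u$.
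\end{proof}

\subsection{Action of $\Aut(\Lambda E_2)$ on $\hE_d$}\label{ss:action}
Boavida de Brito and Horel~\cite{BH} transfer the symmetries of the completion of $E_2$ to $\hE_d$ by tensoring with $E_{d-2}$. We need this construction together with its compatibility with rotations, so we give a proof.

\begin{proposition}\label{p:action}
There is a map
\[
B\Aut(\Lambda E_2)\times B\SO(d-2)\longrightarrow B\Aut(\hE_d)
\]
whose restriction to $B\SO(2)\times B\SO(d-2)$ classifies the action by rotations.
\end{proposition}

\begin{proof}
The tensor product of operads preserves colimits in each variable~\cite[\S2.2.5]{HA}, and the additivity theorem~\cite[Theorem~5.1.2.2]{HA} gives $E_2\otimes E_{d-2}\simeq E_d$. This equivalence is defined by the cartesian product of embeddings and is $\SO(2)\times\SO(d-2)$-equivariant, see~\cite[Remark~5.4.2.14]{HA}.

To a tower of operads $U=\{U_r\}$ we assign a functor $h_U$ from $\calC$ to spaces:
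\[
h_U(\calP)=\lim_t\int_T\colim_r\Map\bigl(U_r(T),\Op(T\otimes E_{d-2},\tau_t\calP)\bigr),
\]
where the integral is the end over the category of trees. The group $\Aut(U)\times\SO(d-2)$ acts on $h_U$, and the construction is natural in $U$. Since $E_2$ is the colimit of the trees mapping to it, for the constant tower we get
\[
h_{E_2}(\calP)\simeq\lim_t\Op(E_2\otimes E_{d-2},\tau_t\calP)\simeq\Op(E_d,\calP)\simeq\Op(\hE_d,\calP).
\]
By Lemmas~\ref{l:aut}~(iii) and~\ref{l:braids}, the map $h_{\Lambda E_2}\to h_{E_2}$ is an equivalence already before taking the end and the limit. All these equivalences respect the action of $\SO(2)\times\SO(d-2)$. Thus $h_{\Lambda E_2}$ is corepresented by $\hE_d$, and by the Yoneda lemma $\Aut(\Lambda E_2)\times\SO(d-2)$ acts on $\hE_d$ extending the rotations.
\end{proof}

\section{Factorization of the rotation action}\label{s:factor}

Let $n=\lfloor d/2\rfloor$, and let $\sfp_i$ denote the Pontryagin classes. Define $e\in H^q(B\SO(d);\Z)$ to be the Euler class if $d=2n$, and the class $\sfp_n$ if $d=2n+1$. Thus $q=2n$ or $q=4n$, and in both cases
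\begin{equation}\label{eq:cohomology}
H^*(B\SO(d);\Q)=\Q[\sfp_1,\ldots,\sfp_{n-1},e].
\end{equation}
The action by rotations gives a map $B\SO(d)\to Z_d$. We denote by
\[
\rho\colon B\SO(d)\longrightarrow\tau_{2p-5}Z_d
\]
its composition with the Postnikov section.

\begin{theorem}\label{t:factor}
For $p>d$ the map $\rho$ factors up to homotopy through $e\colon B\SO(d)\to K(\Z_p,q)$.
\end{theorem}

We will show that on the maximal torus $\rho$ is invariant under a group much larger than the Weyl group. The resulting homotopy orbit space is one of those studied by Clark and Ewing~\cite{CE}.

\subsection{The group $\Gamma$}\label{ss:gamma}
Let $\T=\SO(2)^n$ be the standard maximal torus and $W$ the Weyl group. The group $\mathrm{GL}_n(\Z_p)$ acts on $K=K(\Z_p^n,2)=\widehat{B\T}$. Let $\Gamma\subset\mathrm{GL}_n(\Z_p)$ be generated by $W$ and by the diagonal matrices of determinant $1$ whose diagonal entries are $(p-1)$-st roots of unity. The order of $\Gamma$ divides $(p-1)^nn!$, so it is prime to $p$. By Lemma~\ref{l:aut}~(i), the restriction of $\rho$ to $B\T$ extends, uniquely up to homotopy, to a map $\rho_K\colon K\to\tau_{2p-5}Z_d$.

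\begin{lemma}\label{l:invariant}
The homotopy class of $\rho_K$ is $\Gamma$-invariant.
\end{lemma}

\begin{proof}
It is $W$-invariant because it comes from $B\SO(d)$. For $u\in\Z_p^\times$ let $D_i(u)$ be the multiplication of the $i$-th coordinate by $u$. By Lemma~\ref{l:cover} and Proposition~\ref{p:action}, the map $B\T\to B\Aut(\hE_d)$ extends to a map on $K(\Z_p,2)\times B\SO(2)^{n-1}$ whose free homotopy class is invariant under $D_1(u)$. Two lifts of this map to $Z_d$ differ by a deck transformation. Hence $\rho_KD_1(u)\simeq\vartheta\rho_K$ for some self-equivalence $\vartheta$ of $\tau_{2p-5}Z_d$. If $w\in W$ is the transposition of the first two coordinates, then
\[
\rho_KD_2(u)\simeq\rho_KwD_2(u)=\rho_KD_1(u)w\simeq\vartheta\rho_Kw\simeq\vartheta\rho_K\simeq\rho_KD_1(u).
\]
So $\rho_K$ is invariant under $D_2(u)D_1(u)^{-1}$. These matrices with $u^{p-1}=1$, together with $W$, generate $\Gamma$.
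\end{proof}

\begin{lemma}\label{l:descent}
Let a finite group $G$ of order prime to $p$ act on a space $B$, and let $Y$ be simply connected, truncated, and $p$-complete. Then the restriction $[B_{hG},Y]\to[B,Y]^G$ is a bijection.
\end{lemma}

\begin{proof}
The space $\Map(B_{hG},Y)$ is the space of sections of a fibration over $BG$ with fiber $\Map(B,Y)$. Each $G$-invariant component $C$ of the fiber defines a subfibration. We have to show that the latter has a section, and that this section is unique up to homotopy. As in Lemma~\ref{l:aut}~(iii), the space $C$ is truncated, nilpotent, and $p$-complete. Its higher homotopy groups and the lower central series quotients of $\pi_1C$ are therefore $\Z_{(p)}$-modules. Take the fiberwise Postnikov tower, with its first stage refined by the lower central series. The obstructions to existence and uniqueness lie in groups $H^i(G;A)$, where $i>0$ and $A$ is a $\Z_{(p)}[G]$-module. These groups vanish.
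\end{proof}

\subsection{Proof of Theorem~\ref{t:factor}}\label{ss:proof_factor}
Write $H^*(K;\F_p)=\F_p[t_1,\ldots,t_n]$ with $\deg t_i=2$. Up to sign, $e$ restricts on the torus to $t_1\cdots t_n$ for even $d$, and to $(t_1\cdots t_n)^2$ for odd $d$. The same formulas hold with $\Z_p$ coefficients, so this restriction is $\Gamma$-invariant. By Lemmas~\ref{l:invariant} and~\ref{l:descent}, both $\rho_K$ and $e$ descend to maps
\[
\bar\rho\colon K_{h\Gamma}\to\tau_{2p-5}Z_d,\qquad\bar e\colon K_{h\Gamma}\to K(\Z_p,q).
\]

One has $H^*(K_{h\Gamma};\F_p)=\F_p[t_1,\ldots,t_n]^\Gamma$. A monomial occurring in an invariant polynomial has all its exponents congruent modulo $p-1$. In degrees $<2p-2$ the exponents are thus equal. Taking into account the sign changes in $W$, we see that in these degrees the invariants are spanned by the powers of $e$. In the same degrees $H^*(K(\Z_p,q);\F_p)$ is polynomial on the fundamental class. So $\bar e$ is an isomorphism on mod $p$ homology in degrees $\leq 2p-3$.

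It follows that the reduced integral homology of the cofiber $C$ of $\bar e$ is uniquely $p$-divisible in degrees $\leq 2p-4$. Hence $\widetilde H^i(C;A)=0$ for $i\leq 2p-4$ and any Ext-$p$-complete abelian group $A$. The obstructions to extending $\bar\rho$ along $\bar e$ lie in $\widetilde H^{i+1}(C;\pi_iZ_d)$ with $i\leq 2p-5$, so they vanish. Thus $\bar\rho\simeq\theta\bar e$ for some map $\theta$.

The maps $\rho$ and $\theta e$ are homotopic on $B\T$. By Lemma~\ref{l:descent} they are homotopic on $(B\T)_{hW}=B\calN$, where $\calN$ is the normalizer of $\T$. Since $p$ does not divide $|W|$, the map $B\calN\to B\SO(d)$ is a mod $p$ homology equivalence. Therefore $\rho\simeq\theta e$. \qed

\part{Bounding the number of deloopings}\label{part2}

In this part $d\geq 6$, $n=\lfloor d/2\rfloor$, and $N=4n-5$. In Section~\ref{s:gauge} we prove the bound for an arbitrary oriented vector bundle of rank $d$. In Section~\ref{s:diff} we apply it to tangent bundles, and also to trivial bundles over discs of smaller dimension.

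\section{Gauge groups}\label{s:gauge}

Let $(M,M_0)$ be a finite $CW$-pair of dimension $\leq d$, and let $\xi\colon M\to B\SO(d)$ be an oriented vector bundle. For a group $H$ with a homomorphism $\SO(d)\to H$ we put
\[
\calG_H=\Omega\Map_{M_0}(M,BH),
\]
where the maps agree with $\xi$ on $M_0$ and the base point is $\xi$. Let $\Bun(\xi)$ be the space of orientation preserving bundle maps $\xi\to\xi$ which cover an arbitrary self-map of $M$ and are the identity over $M_0$. Those that cover the identity form the gauge group $\calG_{\SO(d)}$. We consider the composition
\begin{equation}\label{eq:X}
X=\hofib\bigl(\calG_{\SO(d)}\to\calG_{\Top(d)}\bigr)\longrightarrow\calG_{\SO(d)}\longrightarrow\Bun(\xi).
\end{equation}

\begin{theorem}\label{t:gauge}
Assume that $H^k(M,M_0;\Q)\neq 0$ for some $k\leq 4n-8$, and let $t\geq 2$.

\textup{(i)} The map $X\cov t\to\Bun(\xi)$ does not factor up to homotopy through a $(k+2)$-fold loop space.

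\textup{(ii)} For any $r\geq 0$, the map $(\Omega^rX)\cov t\to\Omega^r\Bun(\xi)$ does not factor up to homotopy through an infinite loop space.
\end{theorem}

\subsection{The space $X'$}\label{ss:Xprime}
The action of $\OO(d)$ on $E_d$ extends to $\Top(d)$, which gives a map $B\Top(d)\to B\Aut(E_d)$, see~\cite[\S1.1.2]{KK}. We use the following result of Krannich and Kupers.

\begin{theorem}[{\cite[Corollary~E]{KK}}]\label{t:KK}
For $d\geq 6$ the $(d+1)$-fold loop space of the fiber of $B\Top(d)\to B\Aut(E_d)$ is an infinite loop space.
\end{theorem}

Define
\[
X'=\hofib\bigl(\calG_{\SO(d)}\to\calG_{\Aut(\hE_d)}\bigr).
\]
The first map in~\eqref{eq:X} factors as $X\to X'\to\calG_{\SO(d)}$.

\begin{proposition}\label{p:compare}
For any odd prime $p$, any $r\geq 0$, and any $t\geq 2$, the map $(\Omega^rX)\cov t\to(\Omega^rX')\cov2$ is an $S$-equivalence.
\end{proposition}

\begin{proof}
Let $\Phi_1$ and $\Phi_2$ be the fibers of the two maps
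\[
B\Top(d)\longrightarrow B\Aut(E_d)\longrightarrow B\Aut(\hE_d),
\]
and let $\Phi$ be the fiber of their composition. By Theorem~\ref{t:KK} and Lemma~\ref{l:S_equiv}~(iv), the space $\Omega^m\Phi_1$ is negligible for $m\geq d+1$. By Lemma~\ref{l:covers}~(iii) it is negligible for all $m\geq 0$. By Lemma~\ref{l:aut}~(ii) the homotopy groups of $(\Omega^m\Phi_2)\cov2$ are uniquely $p$-divisible, so this space has the mod $p$ homology of a point, and $\Omega^m\Phi_2$ is negligible too. Applying Lemma~\ref{l:covers}~(ii) to the loops on the fiber sequence $\Phi_1\to\Phi\to\Phi_2$, we get that $\Omega^m\Phi$ is negligible for all $m\geq 0$.

Let $L$ be the fiber of
\[
\Map_{M_0}(M,B\Top(d))\longrightarrow\Map_{M_0}(M,B\Aut(\hE_d)).
\]
It is the space of sections, fixed on $M_0$, of a fibration over $M$ with fiber $\Phi$, and it has a base point given by $\xi$. Attaching the cells of $M\setminus M_0$ one at a time, we obtain $\Omega^mL$ from a point by finitely many fiber sequences with fibers of the form $\Omega^{m+i}\Phi$. Hence $\Omega^mL$ is negligible for all $m$. The fiber of $\Omega^rX\to\Omega^rX'$ is $\Omega^{r+2}L$, and the result follows from Lemma~\ref{l:covers}~(i) and~(ii).
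\end{proof}

\subsection{The map $\delta$}\label{ss:delta}
Let $k$ be as in Theorem~\ref{t:gauge} and put $j=N-k$. The inequality $k\leq 4n-8$ means that $j\geq 3$.

\begin{proposition}\label{p:delta}
For every sufficiently large prime $p$ there are maps $\delta\colon\Bun(\xi)\to\Omega^kS$ and $y'\colon S^j\to X'$ such that the composition
\[
S^j\stackrel{y'}{\longrightarrow}X'\longrightarrow\Bun(\xi)\stackrel{\delta}{\longrightarrow}\Omega^kS
\]
is a unit of $\pi_j\Omega^kS=\Z_p$.
\end{proposition}

\begin{proof}
We begin with the choices that do not depend on $p$. A class $c\in H^m(B\SO(d);\Z)$, viewed as a map to $K(\Z,m)$, induces a homomorphism
\[
c_*\colon\pi_j\calG_{\SO(d)}=\pi_{j+1}\Map_{M_0}(M,B\SO(d))\longrightarrow H^{m-j-1}(M,M_0;\Z).
\]
The generators in~\eqref{eq:cohomology} define a rational equivalence from $B\SO(d)$ to a product of Eilenberg--MacLane spaces. Since $M$ is finite, the corresponding homomorphisms $c_*$ together form a rational isomorphism. The degree of $\sfp_{n-1}$ is $N+1$. So we can choose $y\in\pi_j\calG_{\SO(d)}$ such that
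\begin{equation}\label{eq:y}
e_*y=0,\qquad a=(\sfp_{n-1})_*y\in H^k(M,M_0;\Z)\ \text{ has infinite order}.
\end{equation}
The rational homology of a suspension is spanned by spherical classes. Choose a map $f\colon S^{k+1}\to\Sigma(M/M_0)$ on which the suspension of $a$ takes a non-zero value $\lambda\in\Z$. (If $M_0$ is empty, $M/M_0$ means $M$ with a disjoint base point.) Now let $p>d^2$ be any prime not dividing $\lambda$.

We show that $y$ lifts to $X'$. Since $2p-5\geq j+1+d$, one has
\[
\pi_j\calG_{\Aut(\hE_d)}=\pi_{j+1}\Map_{M_0}(M,Z_d)=\pi_{j+1}\Map_{M_0}(M,\tau_{2p-5}Z_d).
\]
By Theorem~\ref{t:factor} the homomorphism from $\pi_j\calG_{\SO(d)}$ to this group factors through $e_*$. By~\eqref{eq:y} it kills $y$, so $y$ is the image of some $y'\in\pi_jX'$.

It remains to construct $\delta$. Let $I=M\times_{B\SO(d)}M$ be the homotopy pullback. It is a bundle over $M\times M$ with fiber $\SO(d)$, and $\Bun(\xi)$ is the space of sections of the first projection $I\to M$ that agree on $M_0$ with the diagonal section $M\to I$. The cofiber $I/M$ of the diagonal section is equivalent to a complex of dimension $\leq d^2$.

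Since $\dim M\leq d<N+1$, the map $\sfp_{n-1}\xi\colon M\to K(\Z,N+1)$ is null-homotopic. Using the same null-homotopy on the two copies of $M$, we get a map from $I$ to $\Omega K(\Z,N+1)$ which is canonically trivial on the diagonal, that is, a map
\[
\sigma\colon I/M\longrightarrow K(\Z,N).
\]
The map $S^N_{(p)}\to K(\Z_{(p)},N)$ is $(N+2p-3)$-connected, so $\sigma$ lifts to the localized sphere $S^N_{(p)}$. Composition with this lift defines a map
\begin{equation}\label{eq:sigma}
\Bun(\xi)\longrightarrow\Map_*(M/M_0,S^N_{(p)}).
\end{equation}
On gauge transformations $\sigma$ is the fiberwise loop map of $\sfp_{n-1}$. Therefore~\eqref{eq:sigma} sends $y$ to a map $S^j\wedge(M/M_0)\to S^N_{(p)}$ under which the fundamental class pulls back, up to sign, to the $j$-fold suspension of $a$. We define $\delta$ as~\eqref{eq:sigma} followed by
\[
\Map_*(M/M_0,S^N_{(p)})\longrightarrow\Omega^{k+1}S^{N+1}_{(p)}\longrightarrow\Omega^kS^N_{(p)}\longrightarrow\Omega^kS.
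\]
The first arrow is $\varphi\mapsto\Sigma\varphi\circ f$. The second one comes from Serre's retraction $\Omega S^{N+1}_{(p)}\to S^N_{(p)}$, which exists because $N$ and $p$ are odd. The third one is the completion. Then $\delta_*y=\pm\lambda$, which is a unit of $\Z_p$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:gauge}}\label{ss:proof_gauge}
Fix a prime $p>N$ and maps $\delta$, $y'$ as in Proposition~\ref{p:delta}. Since $j\geq 3$, we can view $y'$ as a map to $X'\cov2$. The restrictions of $\delta$ to $X$, to $X'$, and to their covers are also denoted by $\delta$.

(i). Suppose that $X\cov t\to\Bun(\xi)$ factors through $\Omega^{k+2}Y$. After a translation in this loop space we can assume that the map $X\cov t\to\Omega^{k+2}Y$ is pointed. It then extends over $\Omega^{k+2}\Sigma^{k+2}(X\cov t)$, and so does $\delta$. In the square
\[
\begin{CD}
X\cov t@>>>\Omega^{k+2}\Sigma^{k+2}(X\cov t)\\
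@VVV@VVV\\
X'\cov2@>>>\Omega^{k+2}\Sigma^{k+2}(X'\cov2)
\end{CD}
\]
both vertical maps are $S$-equivalences, by Proposition~\ref{p:compare} and Lemma~\ref{l:S_equiv}~(iii). Using the right one, we extend $\delta$ further to a map
\[
h\colon\Omega^{k+2}\Sigma^{k+2}(X'\cov2)\longrightarrow\Omega^kS.
\]
Using the left one, we see that the restriction of $h$ to $X'\cov2$ is homotopic to $\delta$. Therefore the map
\[
h\circ\Omega^{k+2}\Sigma^{k+2}y'\colon\Omega^{k+2}S^{N+2}\longrightarrow\Omega^kS
\]
restricts on the bottom sphere to the unit $\delta y'$. This contradicts Lemma~\ref{l:obstruction}.

(ii). Suppose that $(\Omega^rX)\cov t\to\Omega^r\Bun(\xi)$ factors through an infinite loop space. Since the source is simply connected, the map also factors through a simply connected infinite loop space, which is $S$-acyclic. So $\Omega^r\delta$ is null-homotopic on $(\Omega^rX)\cov t$. By Proposition~\ref{p:compare} it is null-homotopic on $(\Omega^rX')\cov2$, and thus $\delta_*$ vanishes on $\pi_iX'$ for $i>r+2$.

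On the other hand, the elements $\alpha_s\in\pi_{2s(p-1)+2}(S^3)$, $s\geq 1$, have order $p$ and are stably non-trivial~\cite{Toda,Adams}. The adjoint of $\delta y'$ is a $p$-completion $S^N\to S$. Hence $\delta_*(y'\circ\Sigma^{j-3}\alpha_s)\neq 0$ for all $s$, which is a contradiction. \qed

\section{Diffeomorphism groups}\label{s:diff}

\begin{theorem}\label{t:diff}
Let $M$ be a compact oriented smooth manifold of dimension $d\geq 6$, and assume that $H^k(M,\partial M;\Q)\neq 0$ for some $k\leq 4\lfloor d/2\rfloor-8$.

\textup{(i)} Neither $\Diff_\partial(M)$ nor any of its connected covers is a homotopy retract of a $(k+2)$-fold loop space.

\textup{(ii)} No iterated loop space of $\Diff_\partial(M)$ is a homotopy retract of an infinite loop space.
\end{theorem}

Since $H^k(V\times D^k,V\times S^{k-1};\Q)=H^0(V;\Q)$, this has the following consequence.

\begin{theorem}\label{t:exact}
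Let $V$ be a non-empty closed oriented manifold, and let $d=\dim V+k$. If $d\geq 6$ and $k\leq 4\lfloor d/2\rfloor-8$, in particular if $d=8$ or $d\geq 10$, then $\Diff_\partial(V\times D^k)$ has the homotopy type of an $m$-fold loop space if and only if $m\leq k+1$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{t:diff}]
Let $\xi=TM$ and $M_0=\partial M$. Denote by $\Bun^{\OO}(\xi)$ and $\Bun^{\Top}(\xi)$ the spaces of linear and of topological bundle maps $\xi\to\xi$ equal to the identity over the boundary. The derivative gives a square
\[
\begin{CD}
\Diff_\partial(M)@>>>\Bun^{\OO}(\xi)\\
@VVV@VVV\\
\Homeo_\partial(M)@>>>\Bun^{\Top}(\xi).
\end{CD}
\]
By smoothing theory the induced map of vertical fibers over the identity is an equivalence, see~\cite[Theorem~4.2]{BL} and~\cite[Essay~V]{KS}. Both spaces on the right fiber over the space of self-maps of $M$ fixing the boundary, and their fibers are the gauge groups. So the base component of the right vertical fiber is that of $X$. It follows that for every $t\geq 2$ the map~\eqref{eq:X} factors as
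\[
X\cov t\longrightarrow\Diff_\partial(M)\cov t\longrightarrow\Diff_\partial(M)_0\longrightarrow\Bun(\xi).
\]
If $\Diff_\partial(M)$ or one of its connected covers were a retract of a $(k+2)$-fold loop space, then for large $t$ this composition would factor through that loop space. This is impossible by Theorem~\ref{t:gauge}~(i). Statement (ii) follows in the same way from Theorem~\ref{t:gauge}~(ii).
\end{proof}

For discs Theorem~\ref{t:gauge} also applies to the deloopings themselves.

\begin{theorem}\label{t:discs}
\textup{(i)} For $d\geq 8$ the space $B\Diff_\partial(D^d)$ has the homotopy type of an $m$-fold loop space if and only if $m\leq d$.

\textup{(ii)} For $d\geq 6$ neither $\Top(d)/\OO(d)$ nor any of its connected covers is an $H$-space. In particular the $d$-fold loop structure~\eqref{eq:morlet} does not extend to a $(d+1)$-fold one.

\textup{(iii)} For $d\geq 6$ no iterated loop space of $\Diff_\partial(D^d)$ is an infinite loop space.
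\end{theorem}

\begin{proof}
Take $(M,M_0)=(D^k,S^{k-1})$ with the trivial bundle of rank $d$. The base component of $X$ is then $\Omega_0^{k+1}(\Top(d)/\OO(d))$.

(i). For $d\geq 8$ the value $k=d-1$ satisfies $k\leq 4n-8$, and by~\eqref{eq:morlet} the base component of $X$ is $B\Diff_\partial(D^d)$. By Theorem~\ref{t:gauge}~(i) it is not a $(d+1)$-fold loop space.

(ii). Take $k=0$. If some connected cover of $\Top(d)/\OO(d)$ is an $H$-space, then so is $Y=(\Top(d)/\OO(d))\cov{t+1}$ for large $t$. A connected $H$-space $Y$ is a retract of $\Omega\Sigma Y$. Thus $X\cov t=\Omega Y$ is a retract of a double loop space, contrary to Theorem~\ref{t:gauge}~(i). An extension of the structure~\eqref{eq:morlet} would make the $d$-connected cover of $\Top(d)/\OO(d)$ a loop space.

(iii) follows from~\eqref{eq:morlet} and from Theorem~\ref{t:gauge}~(ii) with $k=0$ and $r\geq d+1$.
\end{proof}

\begin{remark}\label{r:range}
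The assumption $d\geq 6$ is used in Theorem~\ref{t:KK} and in the inequality $d<N+1$. The assumption $k\leq 4n-8$ is used to lift the sphere $y'$ to the $2$-connected cover of $X'$. For $d\geq 6$ the cases left out of Theorem~\ref{t:exact} are $k\geq 5$ in dimensions $6$ and $7$, and $k=9$ in dimension $9$. In particular, for $d=6,7,9$ we know by Theorem~\ref{t:discs} that Morlet's delooping cannot be continued, but we do not know whether $\Diff_\partial(D^d)$ admits an unrelated $(d+2)$-fold loop structure.
\end{remark}

\end{document}
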